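# Which blow-up rates occur for the critical generalized KdV equation?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite time blow-up of $H^1$ solutions of the quintic KdV equation with mass close to that of the ground state. Among mildly regular rates slower than $(T-t)^{-1}$, we give a necessary and sufficient condition for a rate to occur. This yields logarithmic corrections, oscillating rates, and bubbles that escape to infinity arbitrarily slowly. We also prove that every such solution blows up either at the rate $(T-t)^{-2/5}$, which is stable in $H^1$, or strictly faster than $(T-t)^{-3/7}$. Hence the set of blow-up exponents is exactly $\{\frac25\}\cup(\frac37,\infty)$.

## 1. Introduction

Consider
$$u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\mathbb R).\tag{1.1}$$
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$. The flow conserves $\|u\|$ and $E(u)=\frac12\int u_x^2-\frac16\int u^6$. The ground state $Q=(3\operatorname{sech}^2 2x)^{1/4}$ solves $Q''+Q^5=Q$, and $E(Q)=0$. We consider solutions with
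$$\|u_0\|<\|Q\|+\alpha_0,\tag{1.2}$$
where $\alpha_0>0$ is a small absolute constant.

### Previous results

Call $\nu$ a *blow-up exponent* if some solution satisfying (1.2) has $\|u_x(t)\|\sim c(T-t)^{-\nu}$ as $t\uparrow T<\infty$. The best general restriction, due to Martel and Merle [MM2], is that blow-up is faster than self-similar, so $\nu>\frac13$. The following exponents have been constructed:

- $\nu=1$ and all $\nu>\frac{11}{13}$, by Martel, Merle and Raphaël [MMR1, MMR2, MMR3];
- $\nu\in(\frac12,1)$, by Manatova [Ma1];
- $\nu=\frac25$ and $\nu\in(\frac37,\frac12)$, by Martel and Pilod [MP1, MP2];
- $\nu=\frac12$, by Manatova [Ma2], with data arbitrarily close to $Q$ in $H^1$ and a bubble located at $\sigma(t)\sim\frac12\log\frac1{T-t}$.

Martel and Pilod ask whether $\frac25$ and $\nu>\frac37$ are the only exponents, and whether non-power rates such as oscillating ones exist [MP2, §1.3, Problems 3 and 4]. Logarithmic and oscillating rates are also proposed in [Ma2]. For the two-dimensional Zakharov–Kuznetsov equation, Bozgan [B] has constructed some logarithmically corrected rates.

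### New results

A *scale* is a continuous function $\ell:(0,\tau_0]\to(0,\infty)$ with $\ell(0+)=0$. It is a *blow-up scale* if some solution satisfying (1.2) has $\|u_x(t)\|\sim\|Q'\|/\ell(T-t)$. It is *admissible* if it is $C^2$ and
$$\int_0^{\tau_0}\Big(\ell\,(\ell')^2+\ell^2\,\big|(\ell^{5/2})''\big|^2\Big)\,d\tau<\infty .\tag{1.3}$$
It is *regular* if:

- $\ell(\tau)/\tau\to\infty$ as $\tau\to0$;
- $\ell(\tau)\le C\ell(\tau')$ for $\tau\le\tau'$;
- $\ell(\tau')/\ell(\tau)\to1$ when $\tau\to0$ and $\tau'/\tau\to1$.

Regularity is preserved under asymptotic equivalence.

**Theorem 1 (prescribed rates).** *Let $\ell$ be regular and admissible, and not equivalent to a multiple of $\tau^{2/5}$. For every $\delta>0$ there is $u_0$ with $\|u_0-Q\|_{H^1}\le\delta$ whose solution blows up at a finite time $T$, with*
$$\|u_x(t)\|\sim\frac{\|Q'\|}{\ell(T-t)} .$$
*Moreover, there are $u^*\in H^1$ and $C^1$ functions $\lambda,\sigma$ such that, as $t\uparrow T$,*
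$$\lambda(t)\sim\ell(T-t),\qquad \sigma'(t)\sim\ell(T-t)^{-2},\qquad u(t)-\lambda^{-1/2}Q\Big(\frac{\cdot-\sigma}{\lambda}\Big)\to u^*\ \text{ in }L^2 .$$

The main theorem of [Ma2] is the case $\ell=\sqrt{2\tau}$. The next theorem is a converse. It assumes no decay of the data and no regularity of the rate.

**Theorem 2 (rigidity).** *There is $\alpha_0>0$ such that the following holds for every solution satisfying (1.2) that blows up at a finite time $T$.*

1. *$\|u_x(t)\|\sim\|Q'\|/\ell(T-t)$ for some admissible $\ell$.*
2. *Exactly one of the following holds:*
   - *(a) $\|u_x(t)\|\sim c\,(T-t)^{-2/5}$ for some $c>0$;*
   - *(b) $(T-t)^{3/7}\|u_x(t)\|\to\infty$ and $\displaystyle\int^T\frac{dt}{(T-t)^4\|u_x(t)\|^7}<\infty$.*

*Moreover, the data satisfying (1.2) that lead to (a) form an open subset of $H^1$.*

In particular, $\liminf_{t\uparrow T}(T-t)^{2/5}\|u_x(t)\|>0$. This bound is sharp by [MP1].

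**Corollary 3.**

1. *A regular scale is a blow-up scale if and only if it is equivalent to an admissible scale.*
2. *Let $\ell$ be a nondecreasing $C^2$ scale with $\ell/\tau\to\infty$ and $\tau\ell'+\tau^2|\ell''|\le C\ell$. It is a blow-up scale if and only if $\ell\sim c\tau^{2/5}$ or $\int_0\ell^7\tau^{-4}d\tau<\infty$.*
3. *The set of blow-up exponents is exactly $\{\frac25\}\cup(\frac37,\infty)$.*

*Proof.* The scales $c\tau^{2/5}$ occur by [MP1, Theorem 1] and scaling, so part 1 follows from the two theorems. In part 2, necessity is Theorem 2. For sufficiency, $\ell$ is regular and the integrand in (1.3) is $O(\ell^3\tau^{-2}+\ell^7\tau^{-4})$. By Hölder's inequality, $\int\ell^3\tau^{-2}\le(\int\ell^7\tau^{-4})^{3/7}(\int\tau^{-1/2})^{4/7}$. Part 3 follows from part 2 for $\nu<1$ and from [MMR1, MMR3] for $\nu\ge1$. ∎

**Examples.** These follow from part 2 and Theorem 1.

- *Logarithms.* The scale $c\tau^\nu|\log\tau|^k$ occurs for all $c>0$, $\frac37<\nu<1$ and $k\in\mathbb R$. For $\nu=\frac12$, the bubble escapes to infinity exactly when $k\le\frac12$. For $k=\frac12$, its position is $\sigma\sim c^{-2}\log|\log(T-t)|$.
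- *The endpoint.* The scale $\tau^{3/7}|\log\tau|^{-k}$ occurs if and only if $k>\frac17$.
- *Oscillation.* The scale $\tau^{\nu_0+\nu_1\sin\log\log|\log\tau|}$ occurs whenever $\frac37<\nu_0-\nu_1<\nu_0+\nu_1<1$.
- *Arbitrarily slow escape.* If $\Omega(\tau)\to\infty$ as $\tau\to0$, there is a solution with $\sigma(t)\to\infty$ and $\sigma(t)=o(\Omega(T-t))$. Take $\ell^2=\tau/w(|\log\tau|)$, where $w(z)=\sum_j\operatorname{sech}\frac{z-z_j}{10}$ and $z_{j+1}\ge z_j+1$. Then $|w'|,|w''|\le w/10$ and $\tau^{1/2}\lesssim\ell\lesssim\tau^{9/20}$. The position is comparable to $\#\{j:z_j\le|\log(T-t)|\}$, so it suffices to choose the $z_j$ sparse.

Theorem 1 does not treat scales with $\ell=O(\tau)$.

### Method

The constructions in [MMR3, Ma1, Ma2, MP2] use the fact that a soliton crossing a background $f$ formally obeys $2m\,d\lambda^{1/2}/d\sigma=f(\sigma)$, where $m=\frac14\int Q$. Condition (1.3) says that this $f$ belongs to $H^1$.

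Those works subtract a specific background solution. We instead make the height of the solution just ahead of the soliton a fourth modulation parameter, and control its variation by the energy flux there. This gives estimates for all $H^1$ solutions near the soliton family, with no growing weights and no sign condition on $\lambda_t$. Both theorems follow from these estimates.

We use the profiles and the energy–virial idea of [MMR1, MMR3], the weighted identities of Kato [K], and an exponential conjugation as in Pego–Weinstein [PW]. As in [MP2], the construction runs backwards from a prescribed residue.

## 2. Known tools

Let $\Lambda=\frac12+y\partial_y$ and $L=-\partial_y^2+1-5Q^4$. Then $LQ'=0$, $L\Lambda Q=-2Q$, $(\Lambda Q,Q)=0$ and $\int\Lambda Q=-2m$. The matrix of scalar products of $\Lambda Q,Q'$ with $\Lambda Q,y\Lambda Q$ is $\|\Lambda Q\|^2\,\mathrm{Id}$. Put $\Phi=\{Q,\Lambda Q,y\Lambda Q\}$. Let $\mathcal Y$ be the space of smooth functions that are $O(e^{-3|y|/4})$ together with all their derivatives.

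For small $\alpha$, let $\mathcal T_\alpha$ be the set of functions
$$u(x)=\lambda^{-1/2}(Q+\eta)\Big(\frac{x-\sigma}\lambda\Big),\qquad\|\eta\|_{H^1}<\alpha,\qquad(\eta,\Lambda Q)=(\eta,y\Lambda Q)=0 .$$
We use the following published facts.

**(F1) Cauchy theory** [KPV, K]. Equation (1.1) is locally well posed in $H^1$, and $\|u_x\|\to\infty$ at a finite maximal time. On compact time intervals, $u\in C_tH^1$ and $u_{xx}\in L^\infty_xL^2_t$ depend continuously on the data. Schwartz data give Schwartz solutions.

**(F2) Modulation** [Me, MMR1]. The set $\mathcal T_\alpha$ is open. The parameters $\lambda,\sigma$ are unique, continuous in $u$, and $C^1$ along solutions. If $\eta$ is small in $H^1$ but not orthogonal, orthogonality is restored by a dilation and a translation in $y$ of size $O(|(\eta,\Lambda Q)|+|(\eta,y\Lambda Q)|)$.

**(F3) Variational property** [Me, MMR1]. For each small $\alpha$ there is $\alpha_0>0$ such that, if $0<\|u\|<\|Q\|+\alpha_0$ and $E(u)\le\alpha_0\|u_x\|^2$, then $u$ or $-u$ lies in $\mathcal T_{\alpha/2}$.

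**(F4) Weak continuity** ([MM1, Lemma 30]; see also [MMR2, §2]). Let $u_j$ be solutions in $\mathcal T_\alpha$, bounded in $C(I;H^1)$ for a compact interval $I$. If $u_j(t_0)\rightharpoonup\varphi$ in $H^1$ for some $t_0\in I$, then the solution with $u(t_0)=\varphi$ exists on $I$, and $u_j(t)\rightharpoonup u(t)$ for all $t\in I$.

**(F5) Coercivity** ([MM1, Proposition 4], [MMR1, Lemma 2.1]). Both $(Lw,w)$ and
$$\mathcal H(w)=\int\big(3w_y^2+w^2-5Q^4w^2+20yQ^3Q'w^2\big)$$
are at least $c\|w\|_{H^1}^2-C\sum_{\phi\in\Phi}(w,\phi)^2$.

**(F6) Profiles** ([MMR1, MMR3]; see [MP1, Lemma 2.2]). There is an even $R\in\mathcal Y$ with $L(1+R)=1$, and hence $(1+R,Q)=m$. There is $P_0$ with $P_0'\in\mathcal Y$, $(LP_0)'=\Lambda Q$, $P_0(-\infty)=2m$, $P_0(+\infty)=0$ and $(P_0,Q)=m^2$.

Add multiples of $\Lambda Q$ and $Q'$ to $P_0$ and to $-m(1+R)$, so as to obtain functions $P$ and $Z$ orthogonal to $\Lambda Q$ and $y\Lambda Q$. Then $P$ has the same limits as $P_0$, $Z+m\in\mathcal Y$, and
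$$(LP)'=\Lambda Q+c_1Q',\qquad(LZ)'=c_2Q',\qquad(P,Q)=m^2=-(Z,Q).$$

## 3. Estimates for arbitrary solutions in $\mathcal T_\alpha$

We choose a large number $Y$ and put $\theta=e^{-Y/4}$. We then take $\alpha$ small in terms of $Y$. In this section, $c$, $C$ and implicit constants are absolute, while $C_Y$ may depend on $Y$. In particular, any factor $C_Y\alpha^{1/2}$ may be assumed smaller than $\theta$.

Let $u$ be a solution in $\mathcal T_\alpha$ on $[t_0,t^*)$, with energy $E$. We use the variables $y=(x-\sigma)/\lambda$ and $s$, where $ds=\lambda^{-3}dt$ and $s(t_0)=0$.

We compute with Schwartz solutions. The resulting identities and inequalities, in integrated form or for almost every time, extend to $H^1$ solutions by (F1) and (F2). Indeed, second derivatives enter our bounds only through exponentially localized $L^2$ norms.

### 3.1. The decomposition

Let $\psi(y)=\frac2\pi\arctan e^{y/4}$ and $\psi_Y=\psi(\cdot-Y)$. Then $\psi'=\frac1{4\pi}\operatorname{sech}\frac y4$ has integral $1$, and
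$$|\psi''|\le\tfrac14\psi',\qquad|\psi'''|\le\tfrac1{16}\psi',\qquad\psi_Y'\lesssim\psi_Y\lesssim\theta e^{y/4}.$$
Since $(P,\psi_Y')=O(\theta)$ and $(Z,\psi_Y')=-m+O(\theta)$, there are unique $a,b$ such that
$$\eta=bP+aZ+\varepsilon,\qquad(\varepsilon,Q)=(\varepsilon,\psi_Y')=0 .$$
The function $\varepsilon$ is bounded and orthogonal to $\Phi$. It need not decay, but $\varepsilon_y\in L^2$.

Put $\|f\|_-=\|e^{-|y|/8}f\|$ and $\|f\|_+=\|e^{|y|/2}f\|$. Define
$$p=\Big(\frac{a^4+b^4}2\Big)^{1/4},\qquad n=\|\varepsilon_y\|^2+p^4,\qquad N=\|\varepsilon\|_-+\|\varepsilon_y\|_-+\|\varepsilon_{yy}\|_-,$$
$$D^2=\int\psi_Y'(\varepsilon_y^2+\varepsilon_{yy}^2),\qquad W=N+D+p^2 .$$
Clearly $p+\|\varepsilon\|_\infty+\|\varepsilon_y\|\lesssim\alpha$. Both $\eta$ and $\varepsilon$ are orthogonal to $\Lambda Q$, whose integral is nonzero. Hence
$$|f(y)|\lesssim(1+|y|)^{1/2}\|f_y\|\qquad\text{for }f=\eta,\ \varepsilon.\tag{3.1}$$
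Together with $\|\eta\|_\infty^2\le\int|\eta\eta_y|$, this gives
$$\|\varepsilon\|_-^2+\|\eta\|_\infty^4\lesssim n,\qquad\int\eta^6\lesssim\alpha^2n,\qquad p^2+n\le C_Y\|\eta_y\|^2 .\tag{3.2}$$

Integration by parts on each half-line gives $\int e^{-|y|/4}(f-f(0))^2\le64\int e^{-|y|/4}f_y^2$. Since $\varepsilon$ has mean zero for the measure $\psi_Y'\,dy$, it follows that
$$\int\psi_Y'\varepsilon^2\lesssim\int\psi_Y'\varepsilon_y^2\le D^2 .\tag{3.3}$$

### 3.2. The equations

Put $\mu=\lambda_s/\lambda$, $\xi=\sigma_s/\lambda-1$ and $\mathcal R=10Q^3\eta^2+10Q^2\eta^3+5Q\eta^4$. Then
$$\eta_s=(L\eta)_y+\mu\Lambda Q+\xi Q'+\mu\Lambda\eta+\xi\eta_y-(\mathcal R+\eta^5)_y .\tag{3.4}$$
With $\mu_1=\mu+b$ and $\mu_2=\xi+c_1b+c_2a$, this reads
$$\varepsilon_s+b_sP+a_sZ=(L\varepsilon)_y+\mu_1\Lambda Q+\mu_2Q'+\mu\Lambda\eta+\xi\eta_y-(\mathcal R+\eta^5)_y .\tag{3.5}$$
We need two other forms of this equation. Set
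$$\Gamma=bP+a(Z+m),\qquad V=\eta-\Gamma=\varepsilon-ma,\qquad H=\varepsilon_{yy}+\eta^5,\qquad\beta=1+\xi+\mu y .$$
Then
$$\eta_s=-(\eta_{yy}+\eta^5)_y+\beta\eta_y+\tfrac\mu2\eta+S_*,\qquad V_s=-H_y+\beta V_y+\tfrac\mu2V+S,\tag{3.6}$$
where
$$S_*=\mu\Lambda Q+\xi Q'-(5Q^4\eta+\mathcal R)_y,$$
$$S=-b_sP-a_s(Z+m)+\mu_1\Lambda Q+\mu_2Q'+\mu\Lambda\Gamma+\xi\Gamma_y-(5Q^4\varepsilon+\mathcal R)_y .$$
In the original variables, $v(t,x)=\lambda^{-1/2}V$ and $\tilde u(t,x)=\lambda^{-1/2}\eta$ satisfy
$$v_t+(v_{xx}+\tilde u^5)_x=\lambda^{-7/2}S,\qquad\|v_x\|=\lambda^{-1}\|\varepsilon_y\| .\tag{3.7}$$

**Lemma 3.1.** *With $y_+=\max(y,0)$, we have*
$$|\mu_1|+|\mu_2|\lesssim\|\varepsilon\|_-+p^2,\qquad|\mu|+|\xi|\lesssim p+\|\varepsilon\|_-\lesssim\alpha,\tag{3.8}$$
$$|a_s-\tfrac\mu2a|\lesssim D+\theta W,\qquad|a_s|+|b_s|\lesssim D+p^2+\theta W,\tag{3.9}$$
$$\|S_*\|_+\lesssim p+N,\qquad\|S_y\|_+\lesssim W,\qquad|S|\lesssim We^{-y_+/2},\tag{3.10}$$
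$$|b-a|\lesssim p^2+n+\lambda^2|E| .\tag{3.11}$$

*Proof.* Pair (3.5) with $\Lambda Q$ and $y\Lambda Q$. The left side gives zero, so
$$|\mu_1|+|\mu_2|\lesssim\|\varepsilon\|_-+(|\mu|+|\xi|+\|\eta\|_-)\|\eta\|_- .$$
Since $\|\eta\|_-\lesssim p+\|\varepsilon\|_-\lesssim\alpha$, we obtain (3.8), and then the bound on $S_*$. Note that $(p+\|\varepsilon\|_-)^2\lesssim p^2+\alpha N$.

Pair (3.4) with $Q$. The first three terms on the right vanish, and $(\eta,Q)=m^2(b-a)$. Thus $|b_s-a_s|\lesssim p^2+\alpha N$.

We have $|\mathcal R_{yy}|\lesssim e^{-|y|}(\eta^2+\eta_y^2+|\eta\eta_{yy}|)$ and $\|e^{-|y|/8}\varepsilon_y\|_\infty\lesssim N$. Therefore $\|\mathcal R_{yy}\|_+\lesssim p^2+\alpha N$, and $\|S_y\|_+\lesssim W+|a_s|$. Since $S(+\infty)=0$, also $|S|\lesssim(W+|a_s|)e^{-y_+/2}$.

Differentiating $(V,\psi_Y')=-ma$ gives
$$-m(a_s-\tfrac\mu2a)=(H,\psi_Y'')+(\beta\varepsilon_y,\psi_Y')+(S,\psi_Y')=O\big(D+p^5+\theta(W+|a_s|)\big),$$
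where we used (3.3). This proves (3.9) and (3.10).

Finally, $\lambda^2E=E(Q+\eta)=-(\eta,Q)+O(\|\eta_y\|^2+\|\eta\|_-^2+\int\eta^6)$. With (3.2), this gives (3.11). ∎

In particular $\mu^2\lesssim W$. For $f=\varepsilon$ or $f=\varepsilon_y$, Hölder's inequality therefore gives
$$|\mu|\int|y|e^{-|y|/4}f^2\le|\mu|\Big(\int y^4e^{-|y|/4}f^2\Big)^{1/4}N^{3/2}\lesssim\alpha^{1/2}W^2 .\tag{3.12}$$

### 3.3. A linear estimate

**Lemma 3.2.** *Given $C_0$, there are $k_0,B,C>0$ and $\gamma\in(0,\frac1{100})$ with the following property. Let $\mathcal M=L+k_0\tanh(y/B)$. Suppose that $\zeta=e^{\gamma y}z\in H^3$ and $|(z,\phi)|\le\varpi$ for all $\phi\in\Phi$. Then $(\mathcal M\zeta,\zeta)\ge-C\varpi^2$. If also $|\mu_1|+|\mu_2|\le C_0(\|z\|_-+\varpi)$, then*
$$\big(\mathcal M\zeta,\ e^{\gamma y}[(Lz)_y+\mu_1\Lambda Q+\mu_2Q']\big)\le-\tfrac\gamma2\|\zeta\|_{H^2}^2+C\varpi^2 .$$

*Proof.* We fix $k_0$ small, then take $B$ large and $\gamma=B^{-2}$. Put $\varphi=\tanh(y/B)$ and $w=\zeta\operatorname{sech}(y/B)$. Then $\|z\|_-\lesssim\|w\|$ and, for $\phi\in\Phi$,
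$$|(\zeta,\phi)|\le\varpi+C\gamma\|w\|,\qquad|(w,\phi)|\le\varpi+CB^{-1}\|w\| .$$
The first claim follows from (F5).

For the second claim, write
$$e^{\gamma y}(Lz)_y=(L\zeta)_y+\big[-\gamma(\zeta-3\zeta_{yy})+5\gamma Q^4\zeta-3\gamma^2\zeta_y+\gamma^3\zeta\big].$$
Integration by parts and (F5) give
$$\begin{aligned}(\mathcal M\zeta,(L\zeta)_y)&=-\frac{k_0}2\int\Big[\varphi'(3\zeta_y^2+\zeta^2-5Q^4\zeta^2)+20\varphi Q^3Q'\zeta^2-\varphi'''\zeta^2\Big]\\&=-\frac{k_0}{2B}\Big[\mathcal H(w)+O(B^{-1}\|w\|_{H^1}^2)\Big]\le-\frac{ck_0}B\|w\|^2+C\varpi^2 .\end{aligned}$$
Since $(\zeta-\zeta_{yy},\zeta-3\zeta_{yy})\ge\|\zeta\|_{H^2}^2$, the terms in square brackets in the expansion of $e^{\gamma y}(Lz)_y$ contribute at most
$$-\gamma(1-Ck_0-C\gamma)\|\zeta\|_{H^2}^2+C\gamma\|w\|\|\zeta\|_{H^2}\le-\tfrac\gamma2\|\zeta\|_{H^2}^2+C\gamma\|w\|^2 .$$

For $\phi=\Lambda Q$ and $\phi=Q'$, both $L\phi$ and $y\phi$ lie in the span of $\Phi$. Since $|\varphi-y/B|\le|y/B|^3$, we get
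$$|(\mathcal M\zeta,e^{\gamma y}\phi)|\lesssim\varpi+\gamma\|w\| .$$
The terms with $\mu_1,\mu_2$ thus contribute at most $CC_0(\|w\|+\varpi)(\varpi+\gamma\|w\|)$. For large $B$, Young's inequality absorbs all terms containing $w$ into $-ck_0B^{-1}\|w\|^2$. ∎

### 3.4. The main estimates

Write $\langle f\rangle=\int_0^s\lambda^{-2}f\,ds'$, and set
$$X=\langle p^4\rangle,\qquad h=\lambda^{-2}a^3,\qquad n_0=(\lambda^{-2}n)|_{s=0}.$$

**Proposition 3.3.** *At all times,*
$$\lambda^{-2}n+\langle W^2\rangle\le C_Y(n_0+X),\tag{3.13}$$
$$|2h-2h(0)-X|\le C\theta^{1/4}X+C_Yn_0+C\int_0^s(\lambda^{-2}n+|E|)\,p^3,\tag{3.14}$$
$$\int_0^sp^2\le C\alpha^2+C_Y\int_0^sW^2 .\tag{3.15}$$

*Proof.* **Step 1: the soliton region.** Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Put $\chi_Y=\chi(\cdot-Y)$ and $z=\chi_Y\varepsilon$.

For $y\ge Y$ we have $e^{-y/4}\lesssim\psi_Y'$. By (3.3) and the orthogonality of $\varepsilon$,
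$$\|\varepsilon-z\|_-^2+\sum_{\phi\in\Phi}(z,\phi)^2\lesssim\int\psi_Y'\varepsilon_y^2 .$$
Hence $|\mu_1|+|\mu_2|\le C_0(\|z\|_-+D+p^2)$ with an absolute $C_0$. Take $\mathcal M$ and $\gamma$ from Lemma 3.2; they do not depend on $Y$. For $\zeta=e^{\gamma y}z$ and $F=(\mathcal M\zeta,\zeta)$, we have
$$-C\int\psi_Y\varepsilon_y^2\le F\le C_Yn,\qquad W\lesssim\|\zeta\|_{H^2}+D+p^2 .\tag{3.16}$$

By (3.5), $z_s=(Lz)_y+\mu_1\Lambda Q+\mu_2Q'+G$, where
$$\begin{aligned}G={}&[\chi_Y,\partial_yL]\varepsilon-(1-\chi_Y)(\mu_1\Lambda Q+\mu_2Q')-\chi_Y(b_sP+a_sZ)\\&+\chi_Y\big(\mu\Lambda\eta+\xi\eta_y-(\mathcal R+\eta^5)_y\big).\end{aligned}$$
The commutator has order two and is supported in $[Y,Y+1]$. By (3.3), (3.8) and (3.9), the first line contributes $O(e^{\gamma Y}(D+p^2+\theta W))$ to $\|e^{\gamma y}G\|$.

The second line is bounded pointwise by
$$C\chi_Y\big(p^2+\alpha N+\alpha|\varepsilon|+\alpha|\varepsilon_y|+|\mu y\varepsilon_y|\big).$$
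We have $\|e^{\gamma y}\chi_Y\varepsilon_y\|\le C_Y(\|\zeta\|_{H^1}+D)$, and so
$$|\mu|\,\|e^{\gamma y}\chi_Yy\varepsilon_y\|\le|\mu|\,\|e^{\gamma y}\chi_Yy^2\varepsilon_y\|^{1/2}\|e^{\gamma y}\chi_Y\varepsilon_y\|^{1/2}\le C_Y\alpha^{1/2}(W+\|\zeta\|_{H^1}).$$
Altogether, $\|e^{\gamma y}G\|\lesssim e^{\gamma Y}(D+p^2+\theta\|\zeta\|_{H^2})$.

Now $F_s=2(\mathcal M\zeta,e^{\gamma y}z_s)$, $|\mu F|\lesssim\alpha\|\zeta\|_{H^1}^2$ and $e^{2\gamma Y}\le\theta^{-1/2}$. Lemma 3.2 and (3.16) give, for large $Y$,
$$\lambda^2(\lambda^{-2}F)_s+cW^2\le C\theta^{-1/2}(D^2+p^4).\tag{3.17}$$

**Step 2: energy flux.** Put $q=\varepsilon_y$ and $\mathfrak e=q^2-\frac13\eta^6$. Let $S_0=S_*-\Gamma_{yyy}$, so that $\|S_0\|_+\lesssim p+N$. By (3.6),
$$\mathfrak e_s=(H^2-2qH_y)_y+\beta\mathfrak e_y+3\mu\mathfrak e+2qS_y-2\eta^5S_0 .$$
For $\omega=1$ or $\omega=\psi_Y$, it follows that
$$\lambda^2\Big(\lambda^{-2}\int\omega\mathfrak e\Big)_s=-\int\omega'(H^2+2q_yH+\beta\mathfrak e)-2\int\omega''qH+2\int\omega(qS_y-\eta^5S_0).\tag{3.18}$$
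Since $\|e^{-|y|/8}\varepsilon\|_\infty\lesssim\min(\alpha,N)$, the source terms satisfy
$$\int e^{|y|/4}\big(|qS_y|+|\eta^5S_0|\big)\lesssim NW+\big(p^5+\min(\alpha,N)N\big)(p+N)\lesssim W^2 .$$

First take $\omega=1$. By (3.2), $\int\mathfrak e+p^4$ is comparable to $n$. Also $|\lambda^2(\lambda^{-2}p^4)_s|\lesssim W^2$ by (3.9). Hence
$$\lambda^{-2}n\lesssim n_0+\langle W^2\rangle .\tag{3.19}$$

Next take $\omega=\psi_Y$. The source term in (3.18) is $O(\theta W^2)$. The principal part is
$$-\int\psi_Y'(3q_y^2+q^2)-2\int\psi_Y''qq_y\le-\tfrac12D^2 .$$
The remaining terms are bounded by
$$C\int\psi_Y'\Big(|\eta|^5(|q|+|q_y|)+\eta^6+|\xi|q^2+|\mu y|(q^2+\eta^6)\Big)\le C_Y\alpha^{1/2}W^2,$$
using $|\eta|\lesssim p+|\varepsilon|$, (3.3) and (3.12). We integrate in time, and bound the boundary term $\lambda^{-2}\int\psi_Y\eta^6$ by (3.2) and (3.19). This gives
$$\lambda^{-2}\int\psi_Y\varepsilon_y^2+\langle D^2\rangle\lesssim n_0+\theta\langle W^2\rangle .\tag{3.20}$$

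Integrating (3.17) and using (3.16) and (3.20), we obtain
$$\langle W^2\rangle\le C_Yn_0+C\theta^{1/2}\langle W^2\rangle+C\theta^{-1/2}X .$$
The middle term is absorbed for large $Y$. With (3.19) this proves (3.13), and with (3.20) it gives
$$\langle(D+\theta W)^2\rangle\le C_Yn_0+C\theta^{1/2}X .\tag{3.21}$$

**Step 3: the quantity $h$.** We have the exact identity
$$2\lambda^2h_s=ba^3-\mu_1a^3+6a^2(a_s-\tfrac\mu2a).$$
Here $|ba^3-p^4|\lesssim|b-a|p^3$ and $|\mu_1a^3|\lesssim\alpha W^2$. By (3.9), the last term is $O(\theta^{1/4}p^4+\theta^{-1/4}(D+\theta W)^2)$. Now (3.14) follows from (3.11), (3.13) and (3.21).

**Step 4: mass flux.** Let $\omega(y)=\psi_Y(y)-\psi_Y(-y)$. By (3.6),
$$\Big(\int\omega\eta^2\Big)_s=-\int\omega'\big(3\eta_y^2+\beta\eta^2-\tfrac53\eta^6\big)+\int\omega'''\eta^2+2\int\omega\eta S_* .$$
Since $|\omega|\lesssim\theta e^{|y|/4}$, estimates (3.10) and (3.12) bound the right side by
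$$-\tfrac12\int\omega'\eta^2+C\theta p^2+C_YW^2 .$$
The limits of $P$ and $Z$ at $\pm\infty$ give
$$\int\omega'(bP+aZ)^2=m^2a^2+m^2(2b-a)^2+O(\theta p^2)\gtrsim p^2 .$$
Thus $(\int\omega\eta^2)_s\le-cp^2+C_YW^2$. Since $|\int\omega\eta^2|\le\alpha^2$, we obtain (3.15). ∎

## 4. A dichotomy

Put $\kappa=\frac1{200}$. Fix $Y$ so large that Section 3 applies and the coefficient $C\theta^{1/4}$ in (3.14) is at most $\kappa/4$. From now on, constants may depend on this $Y$.

**Proposition 4.1.** *There is $K\ge1$ such that the following holds for small $\alpha$. Let $u$ be a solution in $\mathcal T_\alpha$ on $[t_0,t^*)$, and let $M>0$ satisfy*
$$|E|+\lambda(t_0)^{-2}\|\eta_y(t_0)\|^2\le M,\qquad M\lambda^2\le\alpha^2\ \text{ on }[t_0,t^*).\tag{4.1}$$

1. *At all times, $\lambda^{-2}n+\langle W^2\rangle\lesssim M+X$.*
2. *Whenever $X\ge KM$, we have $a>0$, $\lambda_s<0$, and*
$$\Big|\frac{2h}X-1\Big|\le\kappa,\qquad n\lesssim a^3,\qquad|\mu+a|\lesssim a^{3/2},\qquad\Big|\frac{d\log X}{d\log\lambda}+\frac12\Big|\le\kappa .$$

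*Proof.* By (3.2), $n_0+|h(0)|\lesssim M$. So part 1 follows from (3.13), and (3.14) gives
$$|2h-X|\le\tfrac\kappa4X+C_1(M+\mathcal I),\qquad\mathcal I(s)=\int_0^s(M+X)p^3,$$
with $C_1\ge1$. Put $K=8C_1/\kappa$, and suppose that $X$ first reaches $KM$ at $s_1$.

Part 1 and $M\lambda^2\le\alpha^2$ give $\int_0^{s_1}W^2\lesssim K\alpha^2$. By (3.15), $\int_0^{s_1}p^2\lesssim K\alpha^2$. Hence $\mathcal I(s_1)\le CK^2\alpha^3M\le M$ for small $\alpha$. Since $X$ is nondecreasing,
$$|2h-X|\le\tfrac\kappa2X+C_1\big(\mathcal I(s)-\mathcal I(s_1)\big)\qquad(s\ge s_1).$$
As long as $|2h-X|\le\kappa X$ on $[s_1,s]$, we have $M+X\lesssim\lambda^{-2}a^3$ there. Then $\mathcal I(s)-\mathcal I(s_1)\lesssim\langle p^6\rangle\lesssim\alpha^2X$. By continuity, $|2h-X|\le\kappa X$ for all $s\ge s_1$.

It follows that $a>0$ and $n+\lambda^2|E|\lesssim\lambda^2X\lesssim a^3$. By (3.11), $|b-a|\lesssim p^2$, so $b=a+O(a^2)$. By (3.8) and (3.2), $|\mu+a|\lesssim a^{3/2}$. Finally,
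$$\frac{d\log X}{d\log\lambda}=\frac{\lambda^{-2}p^4}{\mu X}=-\big(1+O(\alpha^{1/2})\big)\frac hX .\qquad∎$$

We now fix $\alpha$, and then fix $\alpha_0$ by (F3).

**Proposition 4.2.** *Suppose that the hypotheses of Proposition 4.1 hold up to the maximal time $T\le\infty$, and that $X$ reaches $KM$. Then $T<\infty$, $X\to\infty$, $\|\eta_y\|\to0$, and $\lambda\sim c(T-t)^{2/5}$ for some $c>0$.*

*Proof.* Constants in this proof may depend on $u$. We work after the time when $X=KM$, and put $f=a\lambda^{-1/2}$.

By Proposition 4.1, $\lambda$ decreases and $\lambda^{-1/2+\kappa}\lesssim X\lesssim\lambda^{-1/2-\kappa}$. Since $a^3$ is comparable to $\lambda^2X$, we get
$$\lambda^\kappa\lesssim f\lesssim\lambda^{-\kappa},\qquad\lambda^{3/2}\lambda_t=-f\,\big(1+O(a^{1/2})\big).\tag{4.2}$$
Hence $T<\infty$, and $\lambda\to0$ by (F1). Then $X\to\infty$ and $\|\eta_y\|\lesssim a\to0$. Using $\sigma_t=\lambda^{-2}(1+\xi)$ and (3.7), we also get
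$$T-t\lesssim\lambda^{5/2-\kappa},\qquad0\le\sigma(T)-\sigma(t)\lesssim\lambda^{1/2-\kappa},\qquad\|v_x\|\lesssim\lambda^{-1/4-\kappa}.\tag{4.3}$$
For $x\ge\sigma+\lambda$, the definition of $v$ and (3.1) give
$$|u-v|\lesssim\lambda^{-1/2}e^{-y/2},\qquad|v+mf|\lesssim(x-\sigma)^{1/2}\lambda^{-1/4-\kappa}.\tag{4.4}$$

It remains to show that $f$ has a positive limit. We compare its values with averages of $u$ at an earlier time. Let $\rho$ be small, and choose times with $\lambda(t')=\rho$ and $\lambda(t_1),\lambda(t_2)\in[\rho^{4/3},\rho^{7/6}]$. Put $d=\rho^{3/4}$ and fix $k\in C_c^\infty(1,2)$ with $\int k=1$. Define
$$A_i(t)=\int u\big(t,\sigma(t_i)+z\,d\big)\,k(z)\,dz,\qquad t'\le t\le t_i .$$

At the points $x$ involved, $y\ge\rho^{-1/4}$ and $x-\sigma(t)\lesssim\lambda(t)^{1/2-\kappa}$. By (4.4), $u-v$ is smaller there than any power of $\rho$, and $|u|\lesssim\rho^{-2\kappa}$. Equation (1.1) gives $|A_i'|\lesssim d^{-3}\rho^{-2\kappa}+d^{-1}\rho^{-10\kappa}$. From (4.3) and (4.4) we obtain
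$$\begin{aligned}|A_i(t_i)-A_i(t')|&\lesssim\rho^{1/4-3\kappa},\\|A_i(t_i)+mf(t_i)|&\lesssim d^{1/2}\rho^{-\frac43(\frac14+\kappa)}\le\rho^{\frac1{24}-2\kappa},\\|A_1(t')-A_2(t')|&\lesssim\rho^{\frac7{12}(\frac12-\kappa)}\rho^{-\frac14-\kappa}\le\rho^{\frac1{24}-2\kappa}.\end{aligned}$$
Thus $|f(t_1)-f(t_2)|\lesssim\rho^{1/32}$.

With $l=\rho^{7/6}$, the oscillation of $f$ on $\{l^{8/7}\le\lambda\le l\}$ is therefore $O(l^{1/40})$. Summing over $l,\,l^{8/7},\,l^{(8/7)^2},\dots$, we find $f=f_\infty+O(\lambda^{1/40})$. Since $f\gtrsim\lambda^{1/200}$, the limit $f_\infty$ is positive. By (4.2), $\lambda^{5/2}\sim\frac52f_\infty(T-t)$. ∎

## 5. Proof of Theorem 2

By (F1), (F3) and continuity, after possibly replacing $u$ by $-u$, we have $u(t)\in\mathcal T_{\alpha/2}$ for $t$ near $T$. Since $\lambda\|u_x\|=\|Q'+\eta_y\|$, we have $\lambda\to0$. Choose $t_0$ near $T$ such that
$$\lambda(t_0)=\max_{[t_0,T)}\lambda,\qquad\lambda(t_0)^2|E|<\min\Big(\frac{\alpha^2}4,\frac{\alpha_0\|Q'\|^2}{16}\Big).\tag{5.1}$$
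Then (4.1) holds with strict inequalities for $M=\frac12\alpha^2\lambda(t_0)^{-2}$.

**Case 1: $X$ reaches $KM$.** Proposition 4.2 gives (a). The scale $c\tau^{2/5}$ is admissible.

**Case 2: $X<KM$ throughout.** Since $\mu$ is bounded and $\lambda\to0$, the variable $s$ ranges over $[0,\infty)$. Proposition 4.1, (3.15) and (3.8) give
$$n=O(\lambda^2),\qquad\int_0^\infty\lambda^{-2}W^2\,ds<\infty,\qquad\int_0^\infty\mu^2\,ds<\infty .\tag{5.2}$$
In particular $\mu\to0$ and $\|\eta_y\|\to0$, so $\lambda\|u_x\|\to\|Q'\|$. Since $\mu=\lambda^2\lambda_t$ and $\mu^2\lesssim W$,
$$\int_{t_0}^T\lambda^3\lambda_t^4\,dt=\int_0^\infty\lambda^{-2}\mu^4\,ds<\infty .$$
This says that $(\lambda^{7/4})_t\in L^4(t_0,T)$. Hölder's inequality gives $\lambda^{7/4}=o((T-t)^{3/4})$. Hardy's inequality gives $\int^T\lambda^7(T-t)^{-4}dt<\infty$. This proves (b), which is incompatible with (a).

To find an admissible scale, let $k\in C_c^\infty(-1,1)$ have integral $1$. For $s\ge1$ define $\log\bar\lambda=k*\log\lambda$, with the convolution taken in $s$. Since $\mu\to0$, we have $\bar\lambda\sim\lambda$. The function $\bar\mu=\bar\lambda_s/\bar\lambda=k*\mu$ belongs to $L^2(ds)$, and $\bar\mu_s=k'*\mu_1-k*b_s$. By Lemma 3.1,
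$$\bar\mu^2+|\bar\mu_s|\lesssim\int_{s-1}^{s+1}W .$$
The function $\bar\lambda$ is $C^2$ in $t$, and
$$\bar\lambda\bar\lambda_t^2\,dt\lesssim\bar\mu^2\,ds,\qquad\bar\lambda^2|(\bar\lambda^{5/2})_{tt}|^2\,dt\lesssim\lambda^{-2}\big(|\bar\mu_s|+\bar\mu^2+\mu^2\big)^2ds .$$
Both are integrable by (5.2), because $\lambda$ varies by a bounded factor on unit intervals of $s$. So $\ell(T-t)=\bar\lambda(t)$ is admissible.

**Openness.** Suppose that $u$ satisfies (a). Then it is in Case 1, and $X(t_1)>KM$ for some $t_1<T$. By continuous dependence, any solution with nearby data satisfies:

- (1.2) and the inequality in (5.1);
- the hypotheses of Proposition 4.1 on $[t_0,t_1]$, strictly and with the same $M$;
- $X(t_1)>KM$.

By part 2 of that proposition and continuity, its scale $\lambda$ decreases after $t_1$, and (4.1) persists, as long as it stays in $\mathcal T_\alpha$. During that time $|E|\le\alpha_0\|u_x\|^2$ by (5.1), so (F3) keeps it in $\mathcal T_{\alpha/2}$. It therefore never leaves $\mathcal T_\alpha$, and Proposition 4.2 gives (a). ∎

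## 6. Proof of Theorem 1

Using the symmetry $u(t,x)\mapsto u(-t,-x)$, we construct solutions that blow up as $t\downarrow0$. We first prescribe $\lambda^{1/2}$ as a function $g$ of the position.

Let $-\infty\le x_*<x_0<\infty$. Let $g\in C^1(\mathbb R)$ be positive on $(x_*,\infty)$ and zero elsewhere, with $g(-\infty)=0$. Put
$$\Theta(x)=\int_{-\infty}^xg^4,\qquad r(x)=\sup_{x_*<x'\le x}\Big(\frac{\Theta(x')^{1/2}}{g(x')}+g(x')\Big),$$
with $r=0$ for $x\le x_*$.

**Proposition 6.1.** *Let $A\ge1$, and let $\delta$ be small in terms of $A$. Assume*
$$g(x)\le Ag(x')\ \text{ for }x\le x',\qquad\|g'\|_{H^1}+r(x_0)\le\delta .$$
*Then there is a solution in $\mathcal T_\alpha$ on an interval $(0,T_0)$, on which $\sigma$ increases from $x_*$ to $x_0$, such that*
$$\|\eta\|_{H^1}\lesssim\delta,\qquad\|\eta_y\|\lesssim\lambda^{1/2},\qquad\Big|\frac{\lambda^{1/2}}{g(\sigma)}-1\Big|+\Big|\frac t{\Theta(\sigma)}-1\Big|\lesssim r(\sigma).\tag{6.1}$$
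*The constants depend only on $A$. Moreover, $\tilde u(t)\to2mg'$ in $L^2$ as $t\downarrow0$.*

*Proof.* **Step 1: approximate solutions.** For large $j$, put $\chi_j=1-\chi(\cdot+j)$ and $g_j=\chi_jg+1/j$. Then $g_j(x)\le Ag_j(x')$ for $x\le x'$. Also, $g_j'$ is supported in $[-j,\infty)$, and $g_j'\to g'$ in $H^1$. Let $u_j$ be the solution with
$$u_j(0,x)=jQ\big(j^2(x+j+1)\big)+2mg_j'(x).$$
We drop the index $j$ from its parameters. In the soliton variable, the second term is supported in $y\ge j^2$. By (F2), at $t=0$,
$$|\lambda^{1/2}-j^{-1}|+|\sigma+j+1|+p+\|\tilde u-2mg_j'\|_{H^1}+\|v-2mg_j'\|_\infty\lesssim e^{-2j}.\tag{6.2}$$
Moreover, $\|u_j\|^2=\|Q\|^2+4m^2\|g'\|^2+o(1)$ and $E(u_j)=E(2mg')+o(1)$.

Let $[0,T_j)$ be the maximal interval on which
$$u_j\in\mathcal T_\alpha,\qquad\sigma<x_0,\qquad\tfrac12<\lambda^{1/2}/g_j(\sigma)<2 .\tag{6.3}$$
On this interval $\lambda\lesssim\delta^2$, so (4.1) holds with $M=1$. Since $\sigma$ increases, $\lambda(t)\le16A^2\lambda(t')$ for $t\le t'$. If $X$ reaches $K$, then $\lambda X$ decreases afterwards, by part 2 of Proposition 4.1. Hence $X\le16A^2K$ throughout.

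Part 1 of that proposition now gives $n\lesssim\lambda^2$ and $\langle W^2\rangle\lesssim1$. By (3.2), (3.7) and Lemma 3.1,
$$\|v_x\|+\|\tilde u\|_\infty\lesssim1,\qquad|\mu|+|\xi|+\|\eta_y\|\lesssim\lambda^{1/2},\qquad|b-a|\lesssim p^2+\lambda^2\lesssim\lambda .\tag{6.4}$$
Conservation of mass and $(\eta,Q)=m^2(b-a)$ give
$$\|\eta\|^2=4m^2\|g'\|^2+O(\lambda)+o(1).\tag{6.5}$$
Thus $\|\eta\|_{H^1}\lesssim\delta$, which improves the first condition in (6.3).

Since $dt=\lambda^2d\sigma/(1+\xi)$, we also have
$$t\lesssim\int_{-j-2}^\sigma g_j^4\lesssim\chi_j(\sigma)^4\Theta(\sigma)+j^{-3}\lesssim\big(r(\sigma)^2+j^{-1}\big)g_j(\sigma)^2 .\tag{6.6}$$
In particular, $t\le\lambda(t)\le1$.

**Step 2: an almost conserved integral.** Fix $t_1\in(0,T_j)$, and put $x_1=\sigma(t_1)$ and $d=t_1^{1/3}$. Fix a smooth $\vartheta_0$ with $\vartheta_0=0$ on $(-\infty,0]$, $\vartheta_0=1$ on $[1,\infty)$, and $\int_0^1\vartheta_0=1$. Set $\vartheta(x)=\vartheta_0((x-x_1)/d)$ and
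$$J(t)=\int v(t,x)\Big[\psi\Big(\frac{x-\sigma}\lambda\Big)-\vartheta(x)\Big]dx,\qquad0\le t\le t_1 .$$
By (3.7),
$$J_s=\lambda^{1/2}\int\big[(H-\beta V)\psi'+S(\psi-\vartheta)\big]dy-\lambda^3\int(v_{xx}+\tilde u^5)\vartheta'\,dx .$$

Since $\psi'$ is even and $V=\varepsilon-ma$, we have $\int(H-\beta V)\psi'=ma+O(W)$. For $t\le t_1$, the function $\vartheta$ vanishes where $y\le0$, so (3.10) gives $\int|S(\psi-\vartheta)|\,dy\lesssim W$. The last integral is $O(d^{-3/2})$, by one integration by parts and (6.4). Finally, $\mu=-a+O(W+\lambda^2)$ by (3.8) and (6.4). The terms containing $a$ therefore cancel in the derivative of $J+2m\lambda^{1/2}$, and
$$\big|(J+2m\lambda^{1/2})_s\big|\lesssim\lambda^{1/2}W+\lambda^{5/2}+\lambda^3d^{-3/2}.$$
By Cauchy–Schwarz and $\lambda(t)\ge t$, the integral of the right side in $s$ is at most
$$\langle W^2\rangle^{1/2}t_1^{1/2}+\int_0^{t_1}\lambda^{-1/2}dt+t_1d^{-3/2}\lesssim t_1^{1/2}.$$

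At $t=t_1$, both $\psi((x-x_1)/\lambda)-\mathbf 1_{x>x_1}$ and $\mathbf 1_{x>x_1}-\vartheta$ have integral zero. Since $|v(x)-v(x_1)|\lesssim|x-x_1|^{1/2}$, we get $|J(t_1)|\lesssim\lambda^{3/2}+d^{3/2}$.

At $t=0$, estimate (6.2) and the same cancellation give
$$J(0)=2m\int g_j'(1-\vartheta)+O(e^{-j})=2m\big(g_j(x_1)-j^{-1}\big)+O(d^{3/2}+e^{-j}).$$
Since $t_1$ was arbitrary, we conclude that on $[0,T_j)$,
$$|\lambda^{1/2}-g_j(\sigma)|\lesssim t^{1/2}+\lambda^{3/2}+e^{-j}.$$
By (6.6) and $g_j\ge1/j$, this yields
$$\Big|\frac{\lambda^{1/2}}{g_j(\sigma)}-1\Big|\lesssim r(\sigma)+j^{-1/2}.\tag{6.7}$$
This improves the last condition in (6.3). Since $\lambda\ge\frac14j^{-2}$, the solution does not blow up at $T_j$. Hence $\sigma(T_j)=x_0$.

**Step 3: the limit.** We have $\|g_j-g\|_{L^4(-j-2,x_0)}\to0$ and $\Theta(-j)\to0$. Integrating $dt=\lambda^2d\sigma/(1+\xi)$ with (6.4) and (6.7) gives, uniformly on $[0,T_j]$,
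$$|t-\Theta(\sigma)|\le Cr(\sigma)\Theta(\sigma)+o(1).\tag{6.8}$$
Along a subsequence, $T_j\to T_0\in(0,\infty)$.

Fix $t'\in(0,T_0)$. By (6.8), for large $j$ the position stays in a compact subset of $(x_*,x_0]$ on $[t',T_j]$. There $\lambda$ is bounded above and below, $u_j$ is bounded in $H^1$, and $\lambda,\sigma$ are uniformly Lipschitz. By Arzelà–Ascoli and (F4), a further subsequence converges weakly at each time to a solution $u$ on $(0,T_0)$, with locally uniform convergence of the parameters. The orthogonality conditions and the estimates pass to the limit. This gives (6.1), $\sigma(0+)=x_*$ and $\sigma(T_0-)=x_0$.

Finally, let $\varphi\in C_c^\infty(x_*,\infty)$. By (6.8), for small $t$ and large $j$ the bubble stays a fixed distance to the left of $\operatorname{supp}\varphi$. By (6.4), $u_j$ is then uniformly bounded on this support. Equation (1.1) gives $|(u_j(t)-u_j(0),\varphi)|\le C_\varphi t$. So every weak $L^2$ limit of $\tilde u(t)$ as $t\downarrow0$ equals $2mg'$ on $(x_*,\infty)$. By (6.5), $\limsup_{t\downarrow0}\|\tilde u(t)\|\le\|2mg'\|$. Hence the limit vanishes elsewhere and the convergence is strong. ∎

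**End of the proof of Theorem 1.** Let $\ell$ be as in the theorem, and choose $A$ with $\ell(\tau)\le A^2\ell(\tau')$ for $\tau\le\tau'$. We may assume that $\delta$ is small in terms of $A$. Define
$$\varsigma(\tau)=-\int_\tau^{\tau_0}\ell^{-2},\qquad x_*=\varsigma(0+),\qquad g(\varsigma(\tau))=\ell(\tau)^{1/2}.$$
Then $\Theta(\varsigma(\tau))=\tau$ and $g'(\varsigma(\tau))=\frac15(\ell^{5/2})'(\tau)$. Moreover,
$$\int(g')^2dx=\frac14\int\ell(\ell')^2d\tau,\qquad\int(g'')^2dx=\frac1{25}\int\ell^2|(\ell^{5/2})''|^2d\tau .$$
By admissibility, $g'\in H^1(x_*,0)$, so $g'$ has a limit at $x_*$. A nonzero limit would give $\ell\sim c\tau^{2/5}$, which is excluded. Thus extending $g$ by zero to the left of $x_*$ keeps $g'$ in $H^1$. Since $\tau/\ell\to0$, we also have $r(x)\to0$ as $x\downarrow x_*$.

Put $\delta'=\delta/20$. Choose $x_1$ close to $x_*$ such that
$$0<g'(x_1)\le\delta',\qquad\|g'\|_{H^1(-\infty,x_1)}+r(x_1)\le\delta' .$$
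This is possible because $g$ is positive and tends to zero at $x_*$. Redefine $g$ to the right of $x_1$ by
$$g'(x_1+z)=\big(g'(x_1)+6\delta'z\big)(1-z)_+\qquad(z\ge0),$$
and put $x_0=x_1+1$. Then $g$ is nondecreasing on $[x_1,\infty)$, and
$$\delta'\le g(x_0)\le3\delta',\qquad\|g'\|_{H^1}\le6\delta',\qquad r(x_0)\le7\delta' .$$
So Proposition 6.1 applies. As $t\downarrow0$, (6.1) and the regularity of $\ell$ give
$$\lambda(t)\sim g(\sigma(t))^2=\ell\big(\Theta(\sigma(t))\big)\sim\ell(t).$$
Since $\|\eta_y\|\to0$, we also have $\lambda\|u_x\|\to\|Q'\|$ and, by (3.2) and (3.8), $\lambda^2\sigma_t\to1$.

It remains to normalize the initial data. Near $T_0$, the scale $\lambda$ exceeds $\rho=(\delta')^2/5$. Hence $\lambda(t_1)=\rho$ for some $t_1\in(0,T_0)$. The number $\rho$ depends only on $\delta$. We may therefore run the construction with $\rho\,\ell(\rho^{-3}\tau)$ in place of $\ell$; this scale satisfies the same hypotheses with the same $A$. For the resulting solution $u$, put
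$$U(t,x)=\rho^{1/2}u\big(t_1-\rho^3t,\ \sigma(t_1)-\rho x\big),\qquad T=\rho^{-3}t_1 .$$
Then $U$ solves (1.1) on $[0,T)$, and $\|U(0)-Q\|_{H^1}=\|\eta(t_1)\|_{H^1}\lesssim\delta$. Its scale is $\rho^{-1}\lambda(\rho^3(T-t))\sim\ell(T-t)$. The asymptotics of $\|U_x\|$ and of the speed, and the convergence to an $H^1$ residue, follow from those of $u$. Since $\delta$ is arbitrarily small, the theorem is proved. ∎
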